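\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=27mm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\fd}{\mathfrak{d}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{Nonradial solutions in every dimension, for Born--Infeld and scalar field equations with Berestycki--Lions nonlinearities}
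\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the autonomous Born--Infeld equation has infinitely many nonradial solutions with finite energy in every dimension $n\ge2$, for every continuous odd nonlinearity satisfying the positive mass conditions of Berestycki and Lions. The same holds for the semilinear scalar field equation. This answers a question of Berestycki and Lions in the remaining dimensions two and three. The solutions consist of many ground states held in equilibrium by their mutual forces. We assume neither uniqueness nor nondegeneracy of the ground state, and the nonlinearity need not be differentiable, even at the origin.
\end{abstract}

\noindent\textbf{MSC2020:} 35J62; 35J61; 35A15; 35B08.

\noindent\textbf{Keywords:} Born--Infeld equation; Berestycki--Lions conditions; nonradial solutions; multi-bump solutions.

\tableofcontents

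\section{Introduction and main results}

We study solutions with finite energy to the Born--Infeld equation
\begin{equation}\label{BI}\tag{$\mathcal{BI}$}
\diver\left(\frac{\nabla u}{\sqrt{1-|\nabla u|^2}}\right)+f(u)=0\qquad\text{in }\R^n,
\end{equation}
which prescribes the mean curvature of a spacelike graph in Lorentz--Minkowski space, and to its semilinear model
\begin{equation}\label{SF}\tag{$\mathcal{SF}$}
\Delta u+f(u)=0\qquad\text{in }\R^n .
\end{equation}
Put $F(s)=\int_0^sf$. We write $\cI(u)$ for the action, that is, the integral of $1-\sqrt{1-|\nabla u|^2}-F(u)$ or of $\frac12|\nabla u|^2-F(u)$, respectively. The function $f\in C(\R)$ is odd and satisfies the conditions of Berestycki \& Lions \cite{BL}:
\begin{enumerate}[(f1)]
\item $\displaystyle-\infty<\liminf_{s\to0}f(s)/s\le\limsup_{s\to0}f(s)/s<0$;
\item $F(t_0)>0$ for some $t_0>0$.
\end{enumerate}
For \eqref{SF} only, we also need the usual growth condition, where $2^*=2n/(n-2)$:
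\begin{enumerate}
\item[(f3)] $\displaystyle\limsup_{s\to+\infty}f(s)s^{1-2^*}\le0$ if $n\ge3$, and $\displaystyle\limsup_{s\to+\infty}f(s)e^{-\beta s^2}\le0$ for all $\beta>0$ if $n=2$.
\end{enumerate}

Berestycki and Lions found infinitely many radial solutions to \eqref{SF} for $n\geq 3$. They asked whether there are nonradial ones, and how many \cite[II, Section 10.8]{BL}. For \eqref{BI}, the main existence theorem of Byeon, Ikoma, Malchiodi \& Mari \cite[Theorem 2.2]{BIMM} gives infinitely many nonradial solutions if $n=4$ or $n\ge6$. We remove the restriction on the dimension.

Let $\cG_k\subset{\rm O}(n)$ be the finite group generated by the rotation of angle $2\pi/k$ in the $(x_1,x_2)$-plane and by the reflections $x_i\mapsto-x_i$, $i\ge2$.

\begin{thm}\label{thm:BI}
Let $n\ge2$, and let $f\in C(\R)$ be odd and satisfy {\rm(f1)} and {\rm(f2)}. For every sufficiently large integer $k$, equation \eqref{BI} has a $\cG_k$-invariant weak solution $u_k\in H^1(\R^n)$ with $\|\nabla u_k\|_\infty<1$. It belongs to $W^{2,q}_{\rm loc}$ for all $q<\infty$, decays exponentially, changes sign, and is not radial about any point. Moreover
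\[
C^{-1}k^2\le\cI(u_k)\le Ck^2
\]
with $C$ independent of $k$. In particular, there are infinitely many nonradial solutions, no two of which are related by an isometry.
\end{thm}

\begin{thm}\label{thm:SF}
Let $n\ge2$, and let $f\in C(\R)$ be odd and satisfy {\rm(f1)--(f3)}. Then the conclusions of Theorem \ref{thm:BI}, apart from the bound $\|\nabla u_k\|_\infty<1$, hold for \eqref{SF}.
\end{thm}

The theorem in \cite{BIMM} also covers, for $n\ge3$, nonlinearities that are flatter at the origin:
\begin{enumerate}
\item[(f1$'$)] the quotient $f(s)/(|s|^{p-2}s)$ is bounded near $0$, and either $p\in(2,2^*]$ and its upper limit at $0$ is negative, or $p=2^*$ and its upper limit is $0$.
\end{enumerate}
In that case the missing dimension five is reached by combining \cite{BIMM} with a symmetry used by Ji \& Luo \cite{JiLuo}. The short proof is in Appendix \ref{app}.

\begin{thm}\label{thm:five}
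Let $n=5$, and let $f\in C(\R)$ be odd and satisfy {\rm(f1$'$)} and {\rm(f2)}. Then \eqref{BI} has a sequence of nonradial, sign-changing weak solutions $u_j\in L^p$ with $\nabla u_j\in L^2$ and $\cI(u_j)\to\infty$.
\end{thm}

\begin{remark}
Among all dimensions and nonlinearities allowed in \cite[Theorem 2.2]{BIMM}, the existence of infinitely many nonradial solutions is now undecided only for $n=3$ under (f1$'$). We do not settle that case, since our construction needs exponential decay.
\end{remark}

\subsection{Earlier results and outline of the method}

Nonradial solutions to \eqref{SF} were found by Bartsch \& Willem \cite{BW} for $n=4$ and $n\ge6$, and by Lorca \& Ubilla \cite{LU} for $n=5$, under superlinearity assumptions. Under (f1)--(f3) alone, Mederski \cite{M} obtained one for $n\ge4$ and infinitely many for $n=4$ and $n\ge6$; see also \cite{JL,LL}. Multiplicity for $n=5$ is due to Ji \& Luo \cite{JiLuo}. For \eqref{BI}, besides \cite{BIMM}, Bieganowski, Ikoma \& Mederski \cite{BIM} found one nonradial solution for each $n\ge4$ when $f$ is $C^1$ and satisfies monotonicity conditions. We know of no earlier nonradial solution to \eqref{BI} with finite energy for $n=2,3$.

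These works gain compactness from a continuous symmetry group. For $n=2,3$, a closed subgroup of ${\rm O}(n)$ whose nonzero orbits are all infinite contains ${\rm SO}(n)$, so another mechanism is needed. The closest result to ours is that of Musso, Pacard \& Wei \cite{MPW}; see also \cite{AMPW}. They construct solutions to \eqref{SF} with dihedral symmetry for every $n\ge2$ by a Lyapunov--Schmidt reduction. This requires a differentiable $f$ and a nondegenerate ground state.

From \cite{MPW} we take the shape of the configuration. Bumps of equal sign attract each other, and bumps of opposite sign repel each other. Positive bumps are placed on $k$ spokes, which pull inward on an outer polygon of bumps of alternating sign. The difficulty is that, under (f1), the ground states may form a continuum and their tails need not have a decay rate. The forces therefore have no asymptotic expansion. We deal with this in three steps.

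First, we use about $k/2\pi$ bumps on each spoke, at mutual distances $\ell$ of order $\log k$. The equilibrium then compares one repulsive force with the sum of about $k$ slightly weaker attractive forces. It survives errors of relative size $e^{o(\ell)}$ in every force (Section \ref{sec:proof}).

Second, we produce a critical point of a functional in which the positions are penalized (Section \ref{sec:pen}). This combines the local deformation of Byeon \& Jeanjean \cite{BJ}, the linking of Coti Zelati \& Rabinowitz \cite{CZR} and a penalization in the spirit of \cite{dPF}. Since the number of bumps diverges, we need a quantitative lower bound for the energy of almost critical points, Lemma \ref{lem:path}.

Third, we bound the force between two neighbours from below, without linearizing $f$. We compare the solution with the translates of a radial one, and this expresses the force as an integral with a sign (Section \ref{sec:force}).

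\section{Ground states of a truncated problem}\label{sec:gs}

We treat both equations together. The Born--Infeld operator is truncated as in \cite{BCD,MP}.

Fix $m>0$ and $s_0\in(0,t_0)$ with $-f(s)\ge ms$ on $[0,s_0]$. Two parameters $s_1>t_0$ and $\tau\in[\frac12,1)$ will be chosen in Lemma \ref{lem:param}. Let $g$ be the odd continuous function such that $g(s)=\max\{-f(s),ms\}$ on $[0,s_1+1]$ and $g(s)/s$ is constant on $[s_1+1,\infty)$. Set
\[
h(s)=(f(s)+g(s))\min\{1,(s_1+1-s)^+\}\quad(s\ge0),\qquad h(s)=0\quad(s<0).
\]
Then $ms^2\le g(s)s\le Ms^2$ for some $M$. The function $h\ge0$ is continuous and supported in $[s_0,s_1+1]$. We have $h-g=f$ on $[0,s_1]$ and $h-g\le f$ on $[0,s_1+1]$. Let $G,H$ be the primitives of $g,h$ vanishing at $0$, and put $F_*=H-G$.

Let $A(\xi)=a(|\xi|)$, where $a(0)=a'(0)=0$ and
\[
a''(t)=(1-\min\{t,\tau\}^2)^{-3/2}\ \text{ for \eqref{BI}},\qquad a''(t)=1\ \text{ for \eqref{SF}}.
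\]
Thus $a''$ is nondecreasing, $a''(0)=1$, $D^2A$ is Lipschitz, and ${\rm Id}\le D^2A\le\Lambda\,{\rm Id}$ for some $\Lambda$. We write
\[
\hat a(t)=ta'(t)-a(t),\qquad \cL v=\diver DA(\nabla v)-g(v).
\]
We use the following standard facts; see \cite{GT}.
\begin{enumerate}[(E1)]
\item If $\diver DA(\nabla v)=\varphi\in L^\infty(B_2)$, then $v\in W^{2,q}_{\rm loc}$ for all $q<\infty$. For some $\vartheta\in(0,1)$,
$\|v\|_{C^{1,\vartheta}(B_1)}+\|v\|_{H^2(B_1)}\le C(\|v\|_{L^2(B_2)}+\|\varphi\|_\infty)$.
\item If $\cL v=0$ in $B_4$ and $x\in B_2$, then $\sup_{B_2}|v|\le C(|v(x)|+\sup_{B_4}v^-)$, and likewise with $v^+$. This is Harnack's inequality for $v+\sup v^-$.
\item If $\cL v=0$ near $x$ and a $C^2$ function $w$ touches $v$ at $x$ from above (below), then $\cL w(x)\ge0$ ($\le0$). This follows from Bony's maximum principle \cite{Bony}.
\item If $v_i\rightharpoonup v$ in $H^1$ and $\diver DA(\nabla v_i)$ is the sum of a bounded sequence in $L^2$ and a null sequence in $H^{-1}$, then $v_i\to v$ in $H^1_{\rm loc}$. This follows from the monotonicity of $DA$.
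\end{enumerate}

\begin{lemma}\label{lem:decay}
Let $Y\subset\R^n$ be finite and let $m\le V\le M$ be measurable. Suppose that $|\varrho|\le C_0$ and that $\varrho=0$ where $\dist(\cdot,Y)>r$. Then the unique solution $v\in H^1$ of $-\diver DA(\nabla v)+Vv=\varrho$ satisfies
\[
\|v\|_{C^{1,\vartheta}(B_1(x))}+\|v\|_{H^2(B_1(x))}\le Ce^{-\sigma\dist(x,Y)}.
\]
Here $\sigma=\sigma(n,m,\Lambda)>0$, and $C$ does not depend on $Y$, $V$ or $x$.
\end{lemma}
\begin{proof}
The operator is strongly monotone and obeys the comparison principle. Let $\psi$ be a mollification of $\dist(\cdot,Y)$ at scale one, and let $z=Ce^{-\sigma\psi}$. Then $|\diver DA(\nabla z)|\le C'\sigma z$. Hence $\pm z$ are barriers for $\sigma$ small and $C$ large. Now apply (E1).
\end{proof}
We take $\sigma$ so small that also $\sigma^2\Lambda\le m$. Consider the $C^1$ functional
\[
I(u)=\int_{\R^n}A(\nabla u)-F_*(u),\qquad u\in H^1(\R^n),
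\]
and its mountain pass level
\[
c_0=\inf_{\gamma\in\Gamma}\max_{[0,1]}I\circ\gamma,\qquad \Gamma=\{\gamma\in C([0,1],H^1):\gamma(0)=0,\ I(\gamma(1))<0\}.
\]
Since $H(s)\le C|s|^r$ for some subcritical $r>2$, we have $c_0>0$. The path $t\mapsto t(t_0-\frac12(|x|-R)^+)^+$, with $R$ large, shows that $c_0\le E_0$, where $E_0$ is independent of $s_1$ and $\tau$. By the maximum principle, a nontrivial critical point $U$ satisfies $0<U\le s_1+1$ and $\max U>s_0$. It tends to zero at infinity, so Lemma \ref{lem:decay} applies to it.

\subsection{Paths through almost critical points}

In this subsection $x=(x',t)$ with $t=x_2$, and $A_t$ is the corresponding component of $DA$. Given $u\in H^1$, let $v\in H^1$ solve
\begin{equation}\label{reg}
-\diver DA(\nabla v)+v=u+F_*'(u).
\end{equation}

\begin{lemma}\label{lem:slice}
Let $\e=\|I'(u)\|$. Then $\|v-u\|_{H^1}\le\e$ and $\|v\|_{H^2}\le C\|u\|_{H^1}$. Moreover, for every $t$,
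\[
\Sigma(t):=\int_{\R^{n-1}}\big(A(\nabla v)-F_*(v)-v_tA_t(\nabla v)\big)(x',t)\,dx'=O(\e\|u\|_{H^1}).
\]
\end{lemma}
\begin{proof}
The first bound follows from strong monotonicity, the second from difference quotients. By \eqref{reg},
\[
\partial_tA(\nabla v)-\diver(v_tDA(\nabla v))=v_t(u-v+F_*'(u)).
\]
The right side differs from $\partial_tF_*(u)$ by $O(\e\|u\|_{H^1})$ in $L^1$. Integrate over the half-space above height $t$. Then replace $F_*(u)$ by $F_*(v)$ on its boundary, using the trace inequality and $|F_*(u)-F_*(v)|\le C(|u|+|v|)|u-v|$.
\end{proof}

For a critical point $U$ we have $v=U$ and $\Sigma\equiv0$, in every coordinate direction. Integrating in $t$ and summing over the directions gives
\begin{equation}\label{poh}
nI(U)=\int_{\R^n}|\nabla U|\,a'(|\nabla U|).
\end{equation}
The same argument applies to the analogous functional $I_{n-1}$ on $H^1(\R^{n-1})$. Its nontrivial critical points therefore have positive energy.

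The next construction inserts a flat piece into a solution, as is done in dimension one in \cite{JT}.

\begin{lemma}\label{lem:path}
Let $U\ne0$ be a critical point of $I$ that is even in $x_2$.
\begin{enumerate}[\rm(i)]
\item There is $\gamma\in\Gamma$ with $\gamma(\frac12)=U$ and $I(\gamma(s))<I(U)$ for $s\ne\frac12$. In particular $I(U)\ge c_0$. If $U$ is radial, the functions $\gamma(s)$ can be taken even in each variable and tending to zero at infinity uniformly in $s$.
\item There is $C$ such that $I(u)\ge c_0-C\|I'(u)\|$ for every $u$ that is even in $x_2$ and close enough to $U$ in $H^1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $u$ be as in (ii), let $v$ and $\e$ be as in Lemma \ref{lem:slice}, and put $w=v(\cdot,0)$ and $w_0=U(\cdot,0)$. Since $v$ is even in $t$, we have $v_t(\cdot,0)=0$. Hence
\[
I_{n-1}(w)=\Sigma(0)=O(\e).
\]
In particular $I_{n-1}(w_0)=0$. As $w_0>0$, it follows that $w_0$ is not critical for $I_{n-1}$. Choose $\phi\in C_c^\infty(\R^{n-1})$ with $I_{n-1}'(w_0)\phi<0$, and take it radial if $U$ is radial. As $u\to U$, the functions $v$ converge to $U$ in $H^1$ and stay bounded in $H^2$, so $w\to w_0$ in $H^1(\R^{n-1})$. Thus there is $c>0$ such that
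\[
I_{n-1}(w+s\phi)\le I_{n-1}(w)-cs
\]
for all small $s\ge0$ and all $u$ near $U$.

\emph{From $v$ to negative energy.} For small $\lambda>0$ and for $\mu\ge0$, define
\[
v_{\lambda,\mu}(x',t)=\begin{cases}v(x',|t|-\lambda-\mu)&\text{if }|t|\ge\lambda+\mu,\\ w+\lambda^3\phi\min\{1,(\lambda+\mu-|t|)/\lambda\}&\text{if }|t|\le\lambda+\mu.\end{cases}
\]
Since $A(\xi',\xi_t)\le A(\xi',0)+\frac\Lambda2\xi_t^2$, we get
\[
I(v_{\lambda,\mu})\le I(v)+C(\lambda+\mu)\e-c\lambda^4-2c\lambda^3\mu+C\lambda^5 .
\]
Let $\lambda$ grow from $0$ to a small fixed value, with $\mu=0$. Then let $\mu$ grow to a large fixed value. The path ends at negative energy. Along it $I\le I(v)+C\e$. If $u=U$, then $I<I(U)$ except at the starting point.

\emph{From $v$ to zero.} For $s\ge0$ put $v^s=v(x',|t|+s)$. Then
\[
I(v^s)=I(v)-2\int_0^s\Sigma-2\int_{\{0<t<s\}}v_tA_t(\nabla v)\le I(v)+Cs\e-2\int_{\{0<t<s\}}v_t^2 .
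\]
If $u=U$ and $s>0$, the last integral is positive, since otherwise $w_0$ would be critical for $I_{n-1}$. For a large fixed $s$ the norm of $v^s$ is so small that $I<\frac12\min\{c_0,I(U)\}$ on the segment from $v^s$ to $0$.

Joining these paths proves (i). It also gives $c_0\le I(v)+C\e\le I(u)+C'\e$, which is (ii).
\end{proof}

\subsection{The set of ground states}

Let $q:\R\to(0,\infty)$ be the decreasing bijection given by $q'=-\sqrt{2G(q)}$ and $q(0)=s_0$. Then $q''=g(q)$. The function that will measure the force between two bumps at distance $d$ is
\begin{equation}\label{K}
K(d)=q(d/2)^2,\qquad\text{which satisfies}\quad \sqrt m\le-K'/K\le\sqrt M .
\end{equation}

\begin{prop}\label{prop:gs}
\begin{enumerate}[\rm(i)]
\item $I$ has a radial critical point $U_0$ with $I(U_0)=c_0$.
\item Let $U$ be a critical point, even in $x_2$, with $I(U)=c_0$. Then $\{U>s_0\}$ is a ball $B_R(z)$ with $R\le R_*$, where $R_*$ is independent of $s_1$ and $\tau$. Moreover $\hat a(|\nabla U|)\le\osc_{[0,s_1+1]}F_*$ on $\R^n$. Outside the ball, $U=W(|x-z|)$ with $W'<0$, and as $r\to\infty$
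\begin{equation}\label{W}
|W'|=(1+o(1))\sqrt{2G(W)},\qquad W''=(1+o(1))g(W),\qquad W(r)=q(r+o(r)).
\end{equation}
\end{enumerate}
\end{prop}
\begin{proof}
\textbf{Step 1:} \emph{radial tails.} Where a critical point $U$ is a radial function,
\begin{equation}\label{ode}
\big(\hat a(|U'|)+F_*(U)\big)'=-\frac{n-1}r|U'|a'(|U'|)\le0 .
\end{equation}
Suppose that $U$ is radial on $\{r\ge R\}$, that $U(R)=s_0$, and that $U<s_0$ for $r>R$. There \eqref{ode} gives $G(U)\le\hat a(|U'|)\le a'(|U'|)^2$. Hence \eqref{poh} implies
\begin{equation}\label{radius}
|S^{n-1}|R^{n-1}\int_0^{s_0}\sqrt G\le nI(U).
\end{equation}
Since $G=-F$ on $[0,s_0]$ and $c_0\le E_0$, this will give the bound $R\le R_*$.

By (E1) and (E2), $|U'|\le CU$ for large $r$. Integrating \eqref{ode} from $r$ to infinity, we get $0\le\hat a(|U'|)-G(U)\le CU^2/r$. This gives the first and the third formula in \eqref{W}. The second then follows from the equation.

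\textbf{Step 2:} \emph{proof of} (i). Given $\gamma\in\Gamma$, replace $\gamma(s)$ by the Schwarz symmetrization of $\gamma(s)^+$, convolved with a radial mollifier at a small scale. The new path is continuous in $H^1$. By the P\'olya--Szeg\H o and Jensen inequalities, its energy exceeds that of $\gamma$ by an arbitrarily small amount. So for every $\e>0$ there is a radial path in $\Gamma$ on which $I\le c_0+\e$.

Let $I_\lambda$ be obtained from $I$ by replacing $H$ with $\lambda H$. We use Jeanjean's theorem \cite[Theorem 1.1]{J}: if $C^1$ functionals $\mathcal A-\lambda\mathcal B$, with $\mathcal A$ coercive and $\mathcal B\ge0$, have a mountain pass geometry with common endpoints, then for almost every $\lambda$ there is a bounded Palais--Smale sequence at the mountain pass level. For some $\lambda\in(1,1+\e)$ it gives such a sequence for $I_\lambda$ in $H^1_{\rm rad}$, at a level in $(0,c_0+\e]$.

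The space $H^1_{\rm rad}$ embeds compactly in $L^r$ for subcritical $r>2$. Together with (E4) and lower semicontinuity, this shows that the weak limit is a nontrivial radial critical point $U_\e$ of $I_\lambda$ with $I_\lambda(U_\e)\le c_0+\e$. Step 1 applies to $I_\lambda$ as well, so the sets $\{U_\e>s_0\}$ lie in a fixed ball. By Lemma \ref{lem:decay}, a subsequence converges in $H^1$ and uniformly as $\e\to0$. The limit $U_0$ is a nontrivial critical point with $I(U_0)\le c_0$. Equality holds by Lemma \ref{lem:path}.

\textbf{Step 3:} \emph{proof of} (ii). We polarize the path of Lemma \ref{lem:path}(i), an idea used in \cite{MVS}. Given a half-space, let $\bar u$ be the reflection of $u$ across its boundary. The polarization $u^\#$ equals $\max\{u,\bar u\}$ in the half-space and $\min\{u,\bar u\}$ outside it. The map $u\mapsto u^\#$ is continuous on $H^1$ and preserves $I$. So $\gamma^\#\in\Gamma$, and $I\circ\gamma^\#$ attains its maximum $c_0$ only at $\frac12$. By the deformation lemma $U^\#$ is a critical point, and hence it is $C^1$.

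Suppose that $U(x)=U(\tilde x)$ with $x\ne\tilde x$, and polarize across the bisector of $x$ and $\tilde x$. Differentiability of $U^\#$ forces $\nabla U(\tilde x)$ to be the mirror image of $\nabla U(x)$. Thus $|\nabla U|$ is constant on each level set, and $\nabla U(x)-\nabla U(\tilde x)$ is parallel to $x-\tilde x$. Comparing the three sides of a triangle, we see that on a regular level set $\nabla U(x)=\lambda x+\text{const}$. Here $\lambda\neq0$, because the level set is a compact hypersurface. Since $|\nabla U|$ is constant on it, the level set is a sphere. For an interval of regular values these spheres are concentric, again because $|\nabla U|$ is constant on each of them.

Every $s\in(0,s_0]$ is a regular value, by Hopf's lemma in a ball contained in $\{U<s\}$ and touching $\{U=s\}$. So Step 1 applies. Finally, let $s$ be any regular value and let $s'>s$ be the next critical value. Then $\nabla U=0$ on all of $\{U=s'\}$. By \eqref{ode}, $\hat a(|\nabla U|)\le F_*(s')-F_*(s)$ on $\{U=s\}$.
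\end{proof}

Define
\[
\cS=\Big\{U:\ I'(U)=0,\ I(U)=c_0,\ U\text{ is even in }x_2,\dots,x_n,\ \int x_1H(U)=0\Big\}.
\]
This set contains $U_0$. For $U\in\cS$ the function $H(U)\ge0$ is nontrivial and has barycentre $0$, so $\{U>s_0\}\subset B_{2R_*}$. By Lemma \ref{lem:decay}, $\cS$ is compact in $H^1$ and in $C^1$, and its elements decay uniformly.

\begin{lemma}\label{lem:param}
We can choose $s_1$ and $\tau$ so that every $U\in\cS$ satisfies $\max U<s_1$ and, in the case of \eqref{BI}, $\max|\nabla U|<\tau$.
\end{lemma}
\begin{proof}
For \eqref{BI}, take $s_1>\max\{t_0,s_0+R_*\}$. Then take $\tau$ so that $\hat a(\tau)=(1-\tau^2)^{-1/2}-1$ exceeds $\osc_{[0,s_1+1]}F_*$. Proposition \ref{prop:gs} gives $|\nabla U|<\tau$, and hence $U\le s_0+R_*$.

For \eqref{SF}, the function $v=(U-s_0)^+\in H^1_0(B_{2R_*})$ satisfies $\|\nabla v\|_2^2\le nE_0$ and $-\Delta v\le f^+(s_0+v)$. If $n\ge3$, then by (f3) the right side is at most $\e v^{2^*-1}+C_\e$ for every $\e>0$, and the Brezis--Kato iteration \cite{BK} bounds $v$ in $L^\infty$. If $n=2$, the right side is bounded in $L^2$ by the Trudinger--Moser inequality. In both cases we get a bound for $\max U$ that is independent of $s_1$, and we take $s_1$ larger than it.
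\end{proof}

From now on $s_1$ and $\tau$ are fixed, and $\gamma$ is the path through $U_0$ given by Lemma \ref{lem:path}(i). Fix $r_0$ so that, outside $B_{r_0}$, all elements of $\cS$ and all $|\gamma(s)|$ are at most $s_0/4$. Fix a radial $\chi\in C_c^\infty(B_{2r_0})$ with $0\le\chi\le1$ and $\chi=1$ on $B_{r_0}$. Put
\[
Z(u)=\int x_1\chi H(u),\qquad \fd(u)=\min_{U\in\cS}\|u-U\|_{L^2(B_{3r_0})}.
\]

\section{Critical points of a penalized functional}\label{sec:pen}

Let $k$ be large, $\alpha=\pi/k$, $e_\theta=(\cos\theta,\sin\theta,0,\dots,0)$ and $2\le N\le k$. To $p=(p_0,\dots,p_N)\in\R^{N+1}$ we associate the radii
\begin{equation}\label{Rp}
R_j=\frac{p_1}{2\sin\alpha}+p_2+\dots+p_j\quad(1\le j\le N),\qquad R_0=R_N\cos\alpha+p_0 ,
\end{equation}
and the points $y_j=R_je_0$ for $j\ge1$ and $y_0=R_0e_\alpha$. Let $Y^+$ be the union of the $\cG_k$-orbits of $y_1,\dots,y_N$. Let $Y^-$ be the orbit of $y_0$, and let $Y=Y^+\cup Y^-$. Each orbit has $k$ points.

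The parameter $p$ varies near a box $\cP=\prod_j[p_j^-,p_j^+]$. We write $\cP_r=\prod_j[p_j^--r,p_j^++r]$. The box, the number $N$ and a length $\ell$ are chosen in Section \ref{sec:proof}. Until then we only use the following property, in which $L_0\le L_1$ are constants and $L_0$ is large.
\begin{enumerate}
\item[(G)] $L_0\log k\le\ell\le L_1\log k$. For $p\in\cP_2$, distinct points of $Y$ are at distance at least $0.9\ell$, and no three of them have all mutual distances less than $1.3\ell$.
\end{enumerate}

Let $X$ be the space of $\cG_k$-invariant functions in $H^1(\R^n)$. For $u\in X$ we set
\[
u_j(x)=u(y_j+x)\quad(j\ge1),\qquad u_0(x)=-u(y_0+O_\alpha x),
\]
where $O_\alpha$ is the rotation of angle $\alpha$ in the $(x_1,x_2)$-plane. These functions are even in $x_2,\dots,x_n$. With $\Pi(p)=\dist(p,\cP)^2$, define on $X\times\cP_2$ the $C^1$ functional
\[
J(u,p)=\frac1k\int_{\R^n}\big(A(\nabla u)+G(u)\big)-\sum_{j=0}^N\int\chi H(u_j)+\sum_{j=0}^NZ(u_j)^2-\Pi(p).
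\]
Put
\[
c=(N+1)c_0,\qquad \rho(u,p)=\max\{\dist(p,\cP),\fd(u_0),\dots,\fd(u_N)\}.
\]
We write $O^*(t)$ for a quantity bounded by $Ck^\nu t$, where $C$ is independent of $k$ and the exponent $\nu$ is an absolute constant. The linear change of variables \eqref{Rp} and its inverse have norm $O^*(1)$. Since $H$ is bounded, $\|u\|_{H^1}\le Ck$ on $\{J\le c+1\}$. Hence $\rho$ has Lipschitz constant $O^*(1)$ on this set.

Let $\varrho$ be the $\cG_k$-invariant function, supported within distance $2r_0$ of $Y$, that is determined by
\[
\varrho_j=(1-2Z(u_j)x_1)\chi h(u_j)\quad\text{on }B_{2r_0}.
\]
It is bounded independently of $k$, $u$ and $p$. By averaging test functions over $\cG_k$ and by direct differentiation, we find
\begin{align}
\|\cL u+\varrho\|_{H^{-1}}&=k\|\partial_uJ\|,\label{Ju}\\
\partial_{R_j}J&=\int\partial_1\chi\,H(u_j)-2Z(u_j)\int\partial_1(x_1\chi)H(u_j)-\partial_{R_j}\Pi.\label{JR}
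\end{align}

\subsection{Almost critical points}

Let $\zeta$ be a radial cutoff function, equal to $1$ on $B_{\ell/8}$, supported in $B_{\ell/4}$ and bounded in $C^2$.

\begin{lemma}\label{lem:almost}
There are $\delta_*\in(0,1)$ and $\nu_1>0$ with the following property for $L_0$ large. Consider, for each $k$ in a diverging sequence, a pair $(u,p)$ such that
\[
\rho(u,p)\le\delta_*,\qquad J(u,p)\le c+k^{-1},\qquad \|J'(u,p)\|\le k^{-\nu_1}.
\]
Then $\dist(p,\cP)\to0$ and $\max_j\dist_{H^1}(\zeta u_j,\cS)\to0$. In particular $\rho(u,p)\to0$.
\end{lemma}
\begin{proof}
Put $\omega=\|J'(u,p)\|+e^{-\sigma\ell/8}$. We take $\nu_1$ and $L_0$ so large that all terms $O^*(\omega)$ below are $o(1/k)$.

\textbf{Step 1:} \emph{regularization.} Let $V=g(u)/u$, with $V=m$ where $u=0$. Let $v\in X$ solve $-\diver DA(\nabla v)+Vv=\varrho$. By \eqref{Ju} and strong monotonicity, $\|u-v\|_{H^1}=O^*(\omega)$.

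Lemma \ref{lem:decay} applies to $v$. So the $v_j$ are uniformly Lipschitz, and $\fd(v_j)\le2\delta_*$. If $\delta_*$ is small, each $v_j$ is uniformly close on $B_{2r_0}$ to an element of $\cS$. Hence $\int_{B_{r_0}}H(v_j)\ge c_*$ for a constant $c_*>0$, and $|v_j|\le s_0/2$ on $B_{2r_0}\setminus B_{r_0}$. By the maximum principle,
\begin{equation}\label{small}
|v|\le s_0/2\quad\text{where }\dist(\cdot,Y)\ge r_0 .
\end{equation}
It follows that on $B_{\ell/4}\setminus B_{r_0}$ the functions $h(u_j)$, $H(u_j)$, $h(\zeta u_j)$ and $H(\zeta u_j)$ are bounded by $C|u_j-v_j|$. Moreover, the $H^1$ norm of $u$ on $\{\dist(\cdot,Y)\ge\ell/8\}$ is $O^*(\omega)$. With $z_j=\zeta u_j$, we obtain from \eqref{Ju} that
\begin{equation}\label{loc}
I'(z_j)=-2Z(u_j)x_1\chi h(z_j)+O^*(\omega)\quad\text{in }H^{-1}.
\end{equation}

\textbf{Step 2:} \emph{the penalization is small.} Test \eqref{loc} with $\partial_1(\zeta v_j)$, which is bounded in $H^1$. In the gradient term replace $z_j$ by $\zeta v_j$. In the other terms replace $\partial_1(\zeta v_j)$ by $\partial_1z_j$. Each replacement costs $O^*(\omega)$, and the left side becomes the integral of a derivative. Thus
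\[
2Z(u_j)\int\partial_1(x_1\chi)H(z_j)=O^*(\omega).
\]
The integral is at least $c_*/2$. So $Z(u_j)=O^*(\omega)$ and $\|I'(z_j)\|=O^*(\omega)$. By \eqref{JR}, $|\nabla\Pi(p)|=2\dist(p,\cP)=O^*(\omega)$. Consequently
\begin{equation}\label{sum}
J(u,p)=\sum_{j=0}^NI(z_j)+O^*(\omega).
\end{equation}

\textbf{Step 3:} \emph{conclusion.} Choose any $j=j(k)$. By Lemma \ref{lem:decay}, a subsequence of $z_j$ converges in $H^1$. The limit $U$ is a nontrivial critical point of $I$, is even in $x_2,\dots,x_n$, and satisfies $\int x_1H(U)=Z(U)=0$. Since $j(k)$ is arbitrary, Lemma \ref{lem:path}(ii) shows that for large $k$ and all $j$
\[
I(z_j)\ge c_0-k\|I'(z_j)\|=c_0-o(1/k).
\]
Together with \eqref{sum} and $J\le c+k^{-1}$, this gives $\max_j|I(z_j)-c_0|\to0$. So every such limit $U$ lies in $\cS$.
\end{proof}

\subsection{The linking argument}

\begin{prop}\label{prop:crit}
If $L_0$ is large, then for all large $k$ the functional $J$ has a critical point $(u,p)$ with $p\in\cP_1$ and the following properties.
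\begin{enumerate}[\rm(i)]
\item $|u|+|\nabla u|\le Ce^{-\sigma\dist(\cdot,Y)}$, and $|u|\le s_0/2$ where $\dist(\cdot,Y)\ge r_0$.
\item As $k\to\infty$, $\max_j\dist_{C^1(B_{\ell/4})}(u_j,\cS)\to0$ and $J(u,p)=(N+1)(c_0+o(1))$.
\item $-\cL u=\varrho$, where $\varrho_j=(1-2Z(u_j)x_1)h(u_j)$ on $B_{r_0}$ and $\varrho=0$ where $\dist(\cdot,Y)\ge r_0$. Moreover
\begin{equation}\label{mult}
2Z(u_j)\int_{B_{r_0}}H(u_j)=-\partial_{R_j}\Pi(p).
\end{equation}
\end{enumerate}
\end{prop}
\begin{proof}
Let $\e=k^{-\nu_2}$, where $\nu_2$ is large compared with $\nu_1$. Take $L_0$ so large that the terms $O^*(e^{-\sigma\ell/4})$ below are smaller than $\e$.

\textbf{Step 1:} \emph{a cutoff that does not raise the energy.} Let $\eta(x)=(1-e^{\sigma(|x|-\ell/4)})^+$, so that $|\nabla\eta|\le\sigma(1-\eta)$. For any $z\in H^1_{\rm loc}$, convexity gives
\[
A(\nabla(\eta z))\le\eta A(\nabla z)+\tfrac12\Lambda\sigma^2(1-\eta)z^2,
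\]
while $G(\eta z)\le G(z)-\frac12m(1-\eta)z^2$. Since $\sigma^2\Lambda\le m$, multiplication by $\eta$ does not increase $A+G$ at any point. Also $|H(\eta z)-H(z)|\le Ce^{-\sigma\ell/4}$ on $B_{2r_0}$, because $h$ has compact support. Hence for all $u\in X$ and $p\in\cP$
\begin{equation}\label{lower}
J(u,p)\ge\sum_jI(\eta u_j)-O^*(e^{-\sigma\ell/4}).
\end{equation}

\textbf{Step 2:} \emph{the test family.} For $(p,t)$ in the cube $Q=\cP_1\times[0,1]^{N+1}$, let $u^{p,t}\in X$ satisfy $u^{p,t}_j=\eta\gamma(t_j)$ on $B_{\ell/4}$ and vanish where $\dist(\cdot,Y)\geq\ell/4$. By evenness $Z(u^{p,t}_j)=0$. Step 1 and the choice of $r_0$ give
\[
J(u^{p,t},p)\le\sum_jI(\gamma(t_j))-\Pi(p)+O^*(e^{-\sigma\ell/4})\le c+\e .
\]
The function $I\circ\gamma$ attains its maximum only at $\frac12$. So there is $c'>0$, independent of $k$, such that $J(u^{p,t},p)\le c-c'$ whenever $(p,t)\in\partial Q$ or $\rho(u^{p,t},p)\ge\delta_*/2$.

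\textbf{Step 3:} \emph{deformation.} Suppose that $\|J'\|$ has a positive lower bound on
\[
\mathcal U=\{\rho\le\delta_*,\ |J-c|\le2\e\}.
\]
Take a locally Lipschitz pseudo-gradient field of norm at most one, cut off so as to vanish outside $\mathcal U$. We arrange that along its flow $J$ never increases, and decreases at rate at least $\frac12\|J'\|$ where $\rho\le\frac34\delta_*$ and $|J-c|\le\e$.

By Lemma \ref{lem:almost}, $\|J'\|>k^{-\nu_1}$ on $\mathcal U\cap\{\rho\ge\delta_*/2\}$ for large $k$. The function $\rho$ has Lipschitz constant $O^*(1)$. By the choice of $\nu_2$, a trajectory therefore cannot pass from $\rho=\frac12\delta_*$ to $\rho=\frac34\delta_*$ while $|J-c|\le\e$. So in finite time the flow deforms the test family into a continuous map $Q\ni z\mapsto(u(z),p(z))$ with $J\le c-\e$. The map is unchanged on $\partial Q$.

Let $\Omega_0$ be the component of $0$ in $\{I<c_0\}$. It contains no function of negative energy, and $I=c_0$ on $\partial\Omega_0$. Let $\phi$ be the signed distance from $\partial\Omega_0$, negative inside, and let $p^*$ be the centre of $\cP$. On the face $t_j=0$ we have $\eta u_j(z)=0$. On the face $t_j=1$ we have $\eta u_j(z)=\eta^2\gamma(1)$, which has negative energy for large $k$. The Poincar\'e--Miranda theorem thus applies to
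\[
z\mapsto\big(p(z)-p^*,\ \phi(\eta u_0(z)),\dots,\phi(\eta u_N(z))\big).
\]
It gives $z$ with $p(z)=p^*$ and $I(\eta u_j(z))=c_0$ for all $j$. By \eqref{lower}, $J>c-\e$ at this point, a contradiction.

Hence $\mathcal U$ contains a Palais--Smale sequence, which is bounded. By (E4) and lower semicontinuity, a weak limit is a critical point with $\rho\le\delta_*$ and $J\le c+2\e$. Lemma \ref{lem:almost} applies to it, and in its proof $v=u$. So (i) and (ii) follow from Lemmas \ref{lem:decay} and \ref{lem:almost}, \eqref{small} and \eqref{sum}. Then (iii) follows from \eqref{Ju} and \eqref{JR}.
\end{proof}

\section{Interaction estimates}\label{sec:force}

In this section $(u,p)$ is given by Proposition \ref{prop:crit}, and $k\to\infty$. Note that $\cL u=0$ in $\{|u|<s_0\}$. Also, for each fixed $r$ and large $k$, we have $\pm u>0$ within distance $r$ of $Y^\pm$.

\subsection{The tails}

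\begin{lemma}\label{lem:crude}
For each $\delta\in(0,\frac12)$ there is $C_\delta$ such that, for large $k$,
\[
u^\pm\le q\big((1-\delta)\dist(\cdot,Y^\pm)-C_\delta\big)\quad\text{on }\R^n .
\]
\end{lemma}
\begin{proof}
By symmetry we consider $u^+$. For $L>0$, let $\psi$ be a mollification of $(1-\delta)\min\{\dist(\cdot,Y^+),L\}$ at a large scale depending only on $\delta$. Then $|\nabla\psi|\le1-\delta$ and $|D^2\psi|$ is small. The function $\psi-q^{-1}(u)$ attains a maximum $\mu$ on $\{u>0\}$, at a point $x$. There $w=q(\psi-\mu)$ touches $u$ from above.

If $\dist(x,Y^+)>r_\delta$, with $r_\delta$ large, then also $\dist(x,Y^-)>r_\delta$, because $u(x)>0$. So $w(x)=u(x)$ and $|q'|$ are small, and at $x$
\[
\diver DA(\nabla w)\le g(w)\,a''(|q'|)(1-\delta)^2+Cw|D^2\psi|<g(w).
\]
This contradicts (E3). Hence $\dist(x,Y^+)\le r_\delta$, which bounds $\mu$ independently of $L$ and $k$. Let $L\to\infty$.
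\end{proof}

Next we compare $u$ with a radial solution, up to a shift that tends to zero. Choose $y=y(k)\in Y$. After an isometry and a change of sign, which exchanges $Y^+$ and $Y^-$, we may assume that $y\in Y^+$ and that $u(y+\cdot)\to U\in\cS$ in $C^1_{\rm loc}$ along a subsequence. Put the origin at the centre of the ball $\{U(\cdot-y)>s_0\}$, which is at bounded distance from $y$. Let $W$ be the tail of $U$, and write $r=|x|$.

Along a further subsequence, $\ell^{-1}Y^\pm$ converge locally to discrete sets $Y_\infty^\pm$. Consider the open convex neighbourhoods of the origin
\[
\Omega_{\rm low}=\{x:|x|<|x-y'|\ \ \forall y'\in Y^-_\infty\},\qquad
\Omega_{\rm up}=\{x:|x|<|x-y'|\ \ \forall y'\in Y^+_\infty\setminus\{0\}\}.
\]

\begin{lemma}\label{lem:fine}
Let $E$ be compact. There is $r_1$ such that, for every $\e\in(0,1)$ and large $k$:
\begin{enumerate}[\rm(i)]
\item if $E\subset\Omega_{\rm low}$, then $u\ge W(r+3\e)$ on $\ell E\setminus B_{r_1}$;
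\item if $E\subset\Omega_{\rm up}$, then $u\le W(r-3\e)$ on $\ell E\setminus B_{r_1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
\textbf{Step 1:} \emph{barriers.} Let $\psi=r+\varphi$, with $\varphi\in C^2$, and consider a point where $r$ is large and $\psi\ge r/2$. Put $b=|W'(\psi)|$ and $P=|\nabla\psi|$. The equation for $W$ gives
\[
\cL(W(\psi))=W''(\psi)\big[a''(bP)P^2-a''(b)\big]-b\Big[D^2A(-b\nabla\psi):D^2\psi-\frac{(n-1)a'(b)}{b\,\psi}\Big].
\]
Define
\[
\cQ(\varphi)=P^2-1=2\partial_r\varphi+|\nabla\varphi|^2,\qquad \cR(\varphi)=|D^2\varphi|+\frac{|\nabla\varphi|}r+\frac{|\varphi|}{r^2}.
\]
Since $a''\ge1$ is nondecreasing, the first bracket has the sign of $\cQ$ and modulus at least $|\cQ|$. The second bracket vanishes for $\varphi=0$ and is $O(\cR)$, because $D^2A$ is Lipschitz. By \eqref{W}, $W''\ge c|W'|$. So there is $c_1>0$ such that
\begin{equation}\label{barrier}
\cR(\varphi)<c_1|\cQ(\varphi)|\quad\Longrightarrow\quad\cL(W(r+\varphi))\text{ has the sign of }\cQ(\varphi).
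\end{equation}

Choose a smooth compact convex body $D$, contained in $\Omega_{\rm low}$ or $\Omega_{\rm up}$ respectively, whose interior contains $E\cup\{0\}$. Let $|\cdot|_D$ be its gauge function. For $s>0$ and $\delta\in(0,1)$, put $\Theta=e^{\sigma_1(|x|_D-s)}$ and
\[
\varphi_0=2-\frac{r_1}r,\qquad\varphi_1=-\frac2{c_1}\log(1-\Theta),\qquad\varphi_2=\frac\delta{\sigma_1}\log(1+\Theta).
\]
The function $\varphi_1$ is defined where $|x|_D<s$. We have $\partial_r|x|_D\ge c_D$, $|\nabla|x|_D|\le C_D$ and $|D^2|x|_D|\le C_D/r$. It follows that, for $i=1,2$,
\[
|\nabla\varphi_i|\le C\partial_r\varphi_i,\qquad \varphi_i\le C(\sigma_1^{-1}+r)\partial_r\varphi_i .
\]
Also $|D^2\varphi_2|\le C(\sigma_1+r^{-1})\partial_r\varphi_2$, and the same bound holds for $\varphi_1$ with the additional term $\frac{c_1}2|\nabla\varphi_1|^2$. Take $\sigma_1$ small and then $r_1$ large, independently of $s$ and $\delta$. Then for $r\ge r_1$
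\begin{equation}\label{Rest}
\cR(\varphi_0)\le\tfrac{c_1}2\partial_r\varphi_0,\qquad\cR(\varphi_1)\le\tfrac{c_1}2(\partial_r\varphi_1+|\nabla\varphi_1|^2),\qquad\cR(\varphi_2)\le\tfrac{c_1}2\partial_r\varphi_2 .
\end{equation}
Where $u>0$, put $w=W^{-1}(\min\{u,s_0\})$. For large $k$ we have $|w-r|\le\e$ on $\partial B_{r_1}$.

\textbf{Step 2:} \emph{proof of} (i). Suppose that $u>0$ on $\{|x|_D\le s\}$, a set containing $B_{2r_1}$. The function $(w-r-\varphi_1)/\varphi_0$ attains a maximum $\e'$ on $\{r\ge r_1,\ |x|_D<s\}$. If $\e'>\e$, the maximum point is interior, and there $W(r+\varphi)$ touches $u$ from below, with $\varphi=\e'\varphi_0+\varphi_1$. But
\[
\cQ(\varphi)\ge2\e'\partial_r\varphi_0+2\partial_r\varphi_1+|\nabla\varphi_1|^2 .
\]
So \eqref{barrier} and \eqref{Rest} contradict (E3). Therefore
\begin{equation}\label{cont}
u\ge W(r+2\e+\varphi_1)\quad\text{on }\{r\ge r_1,\ |x|_D<s\}.
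\end{equation}

Let $s^*$ be the supremum of those $s\le\ell$ for which $u>0$ on $\{|x|_D\le s\}$. Then $s^*\to\infty$, and \eqref{cont} holds for $s=s^*$. Suppose that $s^*<\ell$. Then $u(x_0)=0$ at a point with $|x_0|_D=s^*$. At $x_1=x_0-x_0/|x_0|$ we have $\varphi_1\le C$. So \eqref{cont} and \eqref{W} give
\[
u(x_1)\ge q(|x_0|+o(\ell)).
\]
On the other hand, $\dist(x_0,Y^-)\ge|x_0|+2c\ell$ for some $c>0$, because $D\subset\Omega_{\rm low}$. By (E2) and Lemma \ref{lem:crude},
\[
u(x_1)\le C\sup_{B_4(x_0)}u^-\le q(|x_0|+c\ell).
\]
This is a contradiction. Hence $s^*=\ell$, and (i) follows because $\varphi_1\to0$ on $\ell E$.

\textbf{Step 3:} \emph{proof of} (ii). Take $\delta$ so small that $2|\nabla\varphi_2|^2\le\partial_r\varphi_2$ and $|x|_D\le1-2\delta$ on $E$. Let $s=(1-\delta)\ell$. On $\ell D$ the nearest point of $Y^+$ is $y$, up to a bounded error in the distance. So Lemma \ref{lem:crude} and \eqref{W} give $w\ge r/2$ on $\{u>0\}\cap\ell D\setminus B_{r_1}$, if $r_1$ is large. On the part of this set where $|x|_D=\ell$, they give $r-w\le\delta^2\ell\le\varphi_2$.

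Let $\e'$ be the maximum of $(r-w-\varphi_2)/\varphi_0$ on this set. If $\e'>\e$, it is attained at an interior point. There $W(r+\varphi)$ touches $u$ from above, with $\varphi=-\e'\varphi_0-\varphi_2$. At this point $r+\varphi=w\ge r/2$. Hence $\e'\le r/2$ and $\e'\partial_r\varphi_0\le\frac12$. Thus
\[
-\cQ(\varphi)\ge2\e'\partial_r\varphi_0+2\partial_r\varphi_2-2(\e'\partial_r\varphi_0)^2-2|\nabla\varphi_2|^2\ge\e'\partial_r\varphi_0+\partial_r\varphi_2 .
\]
Again \eqref{barrier} and \eqref{Rest} contradict (E3). So $\e'\le\e$, and (ii) follows because $\varphi_2\to0$ on $\ell E$.
\end{proof}

\subsection{The force between two neighbours}

The stress tensor
\[
\sT=\big(A(\nabla u)+G(u)\big){\rm Id}-DA(\nabla u)\otimes\nabla u
\]
is symmetric and satisfies $\diver\sT=\varrho\nabla u$. By (E1) and Lemma \ref{lem:crude}, for each small $\delta>0$ and large $k$,
\begin{equation}\label{Tbound}
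|\sT|\le C_\delta K\big(2(1-\delta)\dist(\cdot,Y)\big).
\end{equation}
For $y,y'\in Y$ with $d=|y-y'|<1.2\ell$, put $e=(y'-y)/d$. The force exerted by $y'$ on $y$ is
\[
\bF(y,y')=\int_{\{|x-y|=|x-y'|<0.6\ell\}}\sT e=-\bF(y',y).
\]
By (G), the disc of integration lies in the common face of the Voronoi cells of $y$ and $y'$. Let $\varsigma=1$ if $y,y'$ both lie in $Y^+$ or both lie in $Y^-$, and let $\varsigma=-1$ otherwise.

\begin{prop}\label{prop:force}
Fix $\delta\in(0,1)$. Uniformly over pairs with $d\le1.1\ell$ and unit vectors $e'$ with $e'\cdot e\ge\delta$,
\[
\varsigma\,\bF(y,y')\cdot e'=K(d)\,e^{o(\ell)}.
\]
\end{prop}
\begin{proof}
The upper bound follows from \eqref{Tbound}. For the lower bound it suffices to argue along subsequences. So we may use the setting of Lemma \ref{lem:fine} at $y$ and at $y'$. We normalize the sign and the origin at $y$, and $W$ is the tail at $y$. We call a quantity \emph{negligible} if it is $O(K(d)e^{-c\ell})$ for some $c>0$.

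\textbf{Step 1:} \emph{localization.} Write $x=\frac12(y+y')+te+x_\perp$ with $x_\perp\perp e$, and let
\[
\mathcal C=\{|t|\le\delta_2\ell,\ |x_\perp|\le\delta_1\ell\}.
\]
Take $\delta_1$ small and then $\delta_2$ much smaller than $\delta_1^2$. We can arrange that $e'\cdot x\ge\frac\delta2|x|$ on $\mathcal C$. By (G), we can also arrange that all other points of $Y$ are at distance at least $0.7\ell$ from $\mathcal C$, and that $\mathcal C$ lies within $0.6\ell$ of both $y$ and $y'$. Finally, the points of $\mathcal C$ with $|x_\perp|\ge\delta_1\ell/2$ are at distance at least $d/2+c\ell$ from $Y$, so $\sT$ is negligible there.

Let $\zeta=\zeta(x_\perp)$ now denote a cutoff function equal to $1$ for $|x_\perp|\le\delta_1\ell/2$ and to $0$ for $|x_\perp|\ge\delta_1\ell$. Let $\Upsilon:\mathcal C\to[0,1]$ be any Lipschitz function equal to $0$ at $t=-\delta_2\ell$ and to $1$ at $t=\delta_2\ell$. Since $\diver\sT=0$ in $\mathcal C$,
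\begin{equation}\label{flux}
\bF(y,y')\cdot e'=\int_{\mathcal C}\zeta\,\sT e'\cdot\nabla\Upsilon+\text{negligible}.
\end{equation}

\textbf{Step 2:} \emph{the shift function.} For $x\in\mathcal C$, the map $s\mapsto W(|x+se'|)$ is strictly decreasing on $[-1,1]$. Define $\varphi(x)\in[-1,1]$ by
\[
u(x)=W(|x+\varphi(x)e'|).
\]
Put $\varphi(x)=1$ if $u(x)$ lies below all these values, and $\varphi(x)=-1$ if it lies above them. Let $\theta=-\varsigma\varphi$.

A neighbourhood of the limit of $\ell^{-1}\mathcal C$ lies in $\Omega_{\rm low}$ if $\varsigma=1$, and in $\Omega_{\rm up}$ if $\varsigma=-1$. So by Lemma \ref{lem:fine}, for each fixed $\kappa\in(0,\frac14)$ and large $k$,
\begin{equation}\label{oneside}
z:=\varsigma\big(u-W(r+\varsigma\kappa)\big)\ge0\quad\text{within distance $4$ of }\mathcal C .
\end{equation}
Fix $\delta_3\in(0,\delta_2)$. Where $t\le-\delta_3\ell$, both parts of Lemma \ref{lem:fine} apply, so $\theta=o(1)$. Where $t\ge\delta_3\ell$, part (i) at $y'$ gives $\varsigma u\ge q(|x-y'|+o(\ell))$. This is much larger than $W(r-1)$, so $\theta=1$ there.

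Let $E_\kappa=\{x\in\mathcal C:\kappa<\theta<2\kappa\}$. On this set $\varphi$ is $C^1$. We write
\[
\xi=\nabla u(x),\qquad \xi_0=(\nabla W)(x+\varphi e'),\qquad \mu=\xi_0\cdot e',
\]
where $W$ is regarded as a function on $\R^n$. Then $\xi-\xi_0=\mu\nabla\varphi$ and $|\mu|\ge c\delta W(r)$.

We claim that $|\nabla\varphi|\le1/\Lambda$ on $E_\kappa$ if $\kappa$ is small. Let $x\in E_\kappa$. By \eqref{oneside}, either $u>0$ or $u\le CW(r)$ on $B_4(x)$. So (E2) and (E1) bound the $C^{1,\vartheta}(B_1(x))$ norm of $z$ by $CW(r)$. Moreover $z\ge0$ and $z(x)\le C\kappa W(r)$. Taylor's formula then gives $|\nabla z(x)|\le C\kappa^{\vartheta/(1+\vartheta)}W(r)$. Since $|D^2W|\le CW$, the same bound holds for $|\xi-\xi_0|$. This proves the claim, and we fix $\kappa$ accordingly.

\textbf{Step 3:} \emph{an integrand with a sign.} In \eqref{flux} take $\Upsilon=\min\{1,(\theta-\kappa)^+/\kappa\}$. Let $\sT_W$ be the stress tensor of $W$, which is divergence free. The vector field
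\[
\mathbf V(x)=\int_0^{\Upsilon(x)}\sT_W\big(x-\varsigma\kappa(1+s)e'\big)e'\,ds
\]
satisfies $\diver\mathbf V=\sT_W(x+\varphi e')e'\cdot\nabla\Upsilon$. It vanishes at $t=-\delta_2\ell$. It is negligible at $t=\delta_2\ell$ and on the support of $\nabla\zeta$, where $r\ge d/2+c\ell$. Hence $\int\zeta\diver\mathbf V$ is negligible, and
\[
\varsigma\,\bF(y,y')\cdot e'=-\frac1\kappa\int_{E_\kappa}\zeta\,\big[\sT(x)-\sT_W(x+\varphi e')\big]e'\cdot\nabla\varphi+\text{negligible}.
\]
On $E_\kappa$ the two terms containing $G$ cancel exactly. Using $\xi-\xi_0=\mu\nabla\varphi$, we compute
\begin{align*}
\big[\sT-\sT_W\big]e'\cdot\nabla\varphi
&=-\big(DA(\xi)-DA(\xi_0)\big)\cdot(\xi-\xi_0)\\
&\quad+(e'\cdot\nabla\varphi)\big(A(\xi)-A(\xi_0)-DA(\xi)\cdot(\xi-\xi_0)\big)\\
&\le-\big(1-\tfrac\Lambda2|\nabla\varphi|\big)|\xi-\xi_0|^2\le-\tfrac12\mu^2|\nabla\varphi|^2 .
\end{align*}
Consider a line parallel to $e$ with $|x_\perp|\le1$. Along it, $\theta$ crosses $(\kappa,2\kappa)$ within $|t|\le\delta_3\ell$. So the integral of $|\nabla\varphi|^2$ over this part of $E_\kappa$ is at least $\kappa^2/(2\delta_3\ell)$. There $\mu^2\ge K(d+2\delta_3\ell)e^{-o(\ell)}$. Therefore
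\[
\varsigma\,\bF(y,y')\cdot e'\ge K(d)e^{-2\sqrt M\delta_3\ell-o(\ell)}-\text{negligible}.
\]
The negligible term does not depend on $\delta_3$, and $\delta_3>0$ is arbitrarily small.
\end{proof}

Let $\lambda_j=-\partial_{R_j}\Pi(p)$. Integrate $\diver\sT=\varrho\nabla u$ over the Voronoi cell of $y_j$, and take the component along $y_j/|y_j|$. By \eqref{mult}, the right side gives
\[
\int_{B_{r_0}}(1-2Z(u_j)x_1)\partial_1H(u_j)=2Z(u_j)\int_{B_{r_0}} H(u_j)=\lambda_j .
\]
The cell is convex, so its boundary has area $O(r^{n-1})$ in $B_r(y_j)$. By \eqref{Tbound}, the part of the boundary at distance at least $0.55\ell$ from $y_j$ contributes $O(K(1.05\ell))$. We obtain the balance of forces
\begin{equation}\label{balance}
\lambda_j=\sum_{y'\in Y,\ 0<|y'-y_j|\le1.1\ell}\bF(y_j,y')\cdot\frac{y_j}{|y_j|}+O(K(1.05\ell)).
\end{equation}

\section{Proof of Theorem \ref{thm:BI} and Theorem \ref{thm:SF}}\label{sec:proof}

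It remains to choose the box so that the forces make the penalization inactive. Fix $L_0$ as required in Section \ref{sec:pen}, and so large that $\sqrt mL_0\ge1000$. By \eqref{K}, for $\ell\ge L_0\log k$ and every $t$,
\begin{equation}\label{gap}
K(t+0.009\ell)\le k^{-2}K(t).
\end{equation}

\medskip\noindent\textbf{Step 1:} \emph{choice of the configuration.} For $t\ge L_0\log k$, define $\beta(t)$ by $K(\beta(t)t)=kK(t)$. By \eqref{K},
\[
\frac{\log k}{\sqrt M\,t}\le1-\beta(t)\le\frac{\log k}{\sqrt m\,t}\le0.001 .
\]
Let $\ell_i=1.001^iL_0\log k$, and fix an integer $i_1$ with $1.001^{i_1}\ge2\sqrt{M/m}$. Then $\beta(\ell_{i_1})-\beta(\ell_0)\ge1/(2\sqrt ML_0)$. So for some $i<i_1$ the increment $\beta(\ell_{i+1})-\beta(\ell_i)$ is at least $1/(2\sqrt ML_0i_1)$.

Put $\ell=\ell_i$, $\ell'=\ell_{i+1}=1.001\ell$ and $\beta=\frac12(\beta(\ell)+\beta(\ell'))$. By \eqref{K}, there is $\mu\in(0,1)$, independent of $k$, such that
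\begin{equation}\label{cross}
K(\beta\ell)\le k^{1-\mu}K(\ell),\qquad K(\beta\ell')\ge k^{1+\mu}K(\ell').
\end{equation}
Let $N=\lfloor(\beta-\frac12)k/\pi\rfloor$ and $k_1=k^{1-\mu/2}$. Define $\cP$ by
\[
|p_0|\le0.01\ell,\qquad \ell\le p_j\le1.01\ell\quad(2\le j\le k_1),\qquad \ell\le p_j\le\ell'\quad(j=1\text{ or }j>k_1).
\]
For $p\in\cP_2$, consider the lengths
\[
d_j=2R_j\sin\alpha=p_1+2\sin\alpha\sum_{i=2}^jp_i,\qquad d_*=R_N\sin\alpha .
\]
Thus $d_j$ is the distance from $y_j$ to its two rotations by $\pm2\alpha$, and
\[
y_0-y_N=p_0e_\alpha+d_*e_{\alpha+\pi/2}.
\]
By the choice of $N$,
\begin{equation}\label{lengths}
\beta\ell-C\le d_*\le\beta\ell'+C,\qquad d_j\ge p_1\ \text{ for all }j,\qquad d_j\le p_1+C\ \text{ for }j\le k/\ell .
\end{equation}

We check (G). Two points of $Y^+$ with radii $R_i,R_j$ that form an angle $\theta$ have squared distance $(R_i-R_j)^2+4R_iR_j\sin^2(\theta/2)$. Also $|y_0-y_j|^2=R_j^2\sin^2\alpha+(R_0-R_j\cos\alpha)^2$. The points of $Y^-$ are more than $1.9\ell$ apart, and $y_0$ is more than $2\ell$ away from all spokes except the two adjacent ones. It follows that all distances exceed $0.9\ell$. Up to symmetry, the pairs at distance less than $1.3\ell$ are:
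\begin{itemize}
\item the consecutive points $y_{j-1},y_j$, for $2\le j\le N$;
\item $y_j$ and its rotation by $2\alpha$, for those $j<N$ with $d_j<1.3\ell$;
\item $y_N$ and $y_0$.
\end{itemize}
These pairs form no triangle, so (G) holds. Let $(u,p)$ be given by Proposition \ref{prop:crit}. From now on we write $k^{o(1)}$ for $e^{o(\ell)}$.

\medskip\noindent\textbf{Step 2:} \emph{the equilibrium equations.} For $2\le j\le N$ let $T_j=\bF(y_{j-1},y_j)\cdot e_0$, and put $T_1=0$.

If $d_j\le1.1\ell$, the bisector of $y_j$ and its rotation by $\pm2\alpha$ is a plane of symmetry of $u$. So the force between these two points is parallel to the segment joining them. Let $E_j$ be its component along that segment, and put $E_j=0$ if $d_j>1.1\ell$. By Proposition \ref{prop:force},
\begin{equation}\label{TE}
T_j=k^{o(1)}K(p_j)\quad(j\ge2),\qquad E_j=k^{o(1)}K(d_j)\quad(d_j\le1.1\ell).
\end{equation}
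By symmetry $\bF(y_0,y_N)$ lies in the $(x_1,x_2)$-plane. Write it as $Se_\alpha+C_*e_{\alpha+\pi/2}$. Up to errors $O(K(1.05\ell))$, the balance \eqref{balance} reads
\begin{gather*}
\lambda_0=2S,\qquad\lambda_j=T_{j+1}-T_j-2E_j\sin\alpha\quad(1\le j<N),\\
\lambda_N=2C_*\sin\alpha-2S\cos\alpha-T_N-2E_N\sin\alpha .
\end{gather*}
Let $\Xi_i=-\partial_{p_i}\Pi(p)=\sum_j\lambda_j\,\partial R_j/\partial p_i$ and $\cE=k^2K(1.05\ell)$. By \eqref{gap}, $\cE\le k^{-4}K(1.02\ell)$. Using \eqref{Rp}, we get
\begin{equation}\label{Xi}
\begin{gathered}
\Xi_0=2S+O(\cE),\qquad\Xi_1=C_*-\sum_{j\ge1}E_j+O(\cE),\\
\Xi_i=2\sin\alpha\Big(C_*-\sum_{j\ge i}E_j\Big)-T_i+O(\cE)\quad(i\ge2).
\end{gathered}
\end{equation}
On the other hand, by the definition of $\Pi$,
\begin{equation}\label{KKT}
\Xi_i>0\ \text{ if }p_i<p_i^-,\qquad\Xi_i<0\ \text{ if }p_i>p_i^+,\qquad\Xi_i=0\ \text{ otherwise}.
\end{equation}

\medskip\noindent\textbf{Step 3:} \emph{$p\in\cP$ for large $k$.}

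\emph{The variable $p_0$.} Suppose that $|p_0|\ge\delta\ell$ along a subsequence, for some $\delta>0$. Apply Proposition \ref{prop:force} to the pair $(y_0,y_N)$, with $e'=-({\rm sign}\,p_0)e_\alpha$. It shows that $S$ has the sign of $p_0$ and that $|S|\ge k^{-o(1)}K(1.02\ell)$. Then $p_0\Xi_0>0$, contrary to \eqref{KKT}.

Hence $p_0=o(\ell)$ and $|y_0-y_N|=d_*+o(\ell)$. Proposition \ref{prop:force} now gives $C_*=k^{o(1)}K(d_*)$. By \eqref{cross} and \eqref{lengths},
\begin{equation}\label{Cstar}
k^{1+\mu-o(1)}K(\ell')\le C_*\le k^{1-\mu+o(1)}K(\ell).
\end{equation}

\emph{The variable $p_1$.} By \eqref{lengths} and \eqref{TE}, every $E_j$ is at most $k^{o(1)}K(p_1)$, and $E_j=k^{o(1)}K(p_1)$ for $j\le k/\ell$. So
\[
\sum_jE_j=k^{1+o(1)}K(p_1).
\]
If $p_1<\ell$, then \eqref{Xi} and \eqref{Cstar} give $\Xi_1<0$. If $p_1>\ell'$, they give $\Xi_1>0$. Both contradict \eqref{KKT}. So $p_1\in[\ell,\ell']$ and $\Xi_1=0$. Consequently $K(p_1)\ge k^{\mu-o(1)}K(\ell')$, and
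\[
\Xi_i=2\sin\alpha\sum_{j<i}E_j-T_i+O(\cE)\qquad(i\ge2).
\]

\emph{The variables $p_i$, $i\ge2$.} There are three ways to leave the box.
\begin{itemize}
\item If $p_i<\ell$, then $T_i\ge k^{-o(1)}K(\ell)$. By \eqref{Cstar} and $\Xi_1=0$, we have $2\sin\alpha\sum_jE_j\le k^{-\mu+o(1)}K(\ell)$. So $\Xi_i<0$.
\item If $i>k_1$ and $p_i>\ell'$, then $T_i\le k^{o(1)}K(\ell')$, while
\[
2\sin\alpha\sum_{j\le k_1}E_j\ge k^{-\mu/2-o(1)}K(p_1)\ge k^{\mu/2-o(1)}K(\ell').
\]
So $\Xi_i>0$.
\item If $i\le k_1$ and $p_i>1.01\ell$, then $T_i\le k^{-2+o(1)}K(\ell')$ by \eqref{gap}, while $2E_1\sin\alpha\ge k^{-1}K(\ell')$. So $\Xi_i>0$.
\end{itemize}
Each case contradicts \eqref{KKT}. Thus $p\in\cP$.

\medskip\noindent\textbf{Step 4:} \emph{conclusion.} Since $\nabla\Pi(p)=0$, \eqref{mult} gives $Z(u_j)=0$ for all $j$. We know that $\pm u>0$ within distance $r_0$ of $Y^\pm$, and that $|u|\le s_0/2$ elsewhere. So $\varrho=h(u)-h(-u)$.

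By Lemma \ref{lem:param} and Proposition \ref{prop:crit}, for large $k$ we have $|u|<s_1$ and, in the case of \eqref{BI}, $\|\nabla u\|_\infty<\tau$. Both truncations are therefore inactive, and $u$ solves \eqref{BI} or \eqref{SF}. Regularity follows from (E1), and the decay from Proposition \ref{prop:crit}(i). The action is
\[
\cI(u)=kJ(u,p)=k(N+1)(c_0+o(1)),
\]
and $0.15k\le N\le0.16k$.

Finally, $u$ changes sign. The set $\{u<-s_0\}$ is contained in $k$ disjoint balls and meets each of them. It is therefore not a union of concentric spheres, and $u$ is not radial about any point. \qed

\appendix
\section{The five-dimensional case}\label{app}

\begin{proof}[Proof of Theorem \ref{thm:five}]
The proof of \cite[Theorem 2.2]{BIMM} uses the symmetry class only through two properties, and it gives the following statement. Let $f$ be as in Theorem \ref{thm:five}. Let $\cG\subset{\rm O}(n)$ be a compact group, and let $\iota$ be an orthogonal involution normalizing it. Consider the $\cG$-invariant functions with $u\circ\iota=-u$, and assume that:
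\begin{enumerate}[(a)]
\item the maximal number of disjoint unit balls centred on the orbit of $y$ tends to infinity as $|y|\to\infty$;
\item for each $j$ there is an odd map $\pi_j\in C(S^{j-1},H^1)$ with values in this class, with uniformly bounded supports and gradients, such that $\int F(\pi_j(\zeta))\ge1$ for all $\zeta$.
\end{enumerate}
Then \eqref{BI} has a sequence of weak solutions in this class, with $u\in L^p$, $\nabla u\in L^2$ and diverging action. Property (a) gives the compactness hypothesis of the symmetric minimax theorem of \cite{BIMM}, and (b) gives its geometric hypothesis.

Following Ji \& Luo \cite{JiLuo}, identify $\R^5$ with the traceless symmetric $3\times3$ matrices. Let $\cG={\rm SO}(3)$ act by conjugation, and let $\iota x=-x$. No nonzero matrix is fixed. So the orbit of $y$ is connected and has diameter at least $c|y|$, which gives (a).

For (b), start from the maps $\pi_j$ with radial values in \cite[II, Theorem 10]{BL}, which have all the other required properties. Multiply their values by
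\[
\psi_\e(x)=\max\{-1,\min\{1,\e^{-1}\det x\}\}.
\]
This function is invariant, odd and locally Lipschitz, and $|\psi_\e|\to1$ almost everywhere as $\e\to0$. Since $F$ is even, $\int F(\psi_\e\pi_j(\zeta))\ge\frac12$ for all $\zeta$ when $\e$ is small. A dilation then gives (b).

The solutions obtained are odd and nontrivial, so they change sign. An odd function that is radial about a point is either zero or periodic. So they are not radial.
\end{proof}

\end{document}
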